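\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\thm}[1]{Theorem~\ref{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rA}{\mathsf{A}}
\newcommand{\rB}{\mathsf{B}}
\newcommand{\rC}{\mathsf{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Failure of the energy equality]{Failure of the energy equality for
solutions of the unforced Navier-Stokes equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


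\begin{abstract}
We prove that for every $d\geq 11$ the Navier-Stokes equation on $\R^d$,
with no external force, has a weak solution in the class
$C_wL^2\cap L^2H^1$ that violates the energy equality. Its initial energy
is arbitrarily small, and a unit of energy enters through one point at the
initial time. In particular weak solutions of this class are not unique.
The same construction gives a classical finite energy solution of the 3D
Euler equation whose energy concentrates at a point.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the energy balance for the Navier-Stokes equations
\begin{align}
 u_t + \diver(u\otimes u) + \n p & = \nu \Delta u ,\label{nse}\\
 \n \cdot u & = 0, \label{diver}
\end{align}
on $\R^d$, $d\geq3$, with a fixed viscosity $\nu>0$ and no force. By a weak
solution we mean a solution in the sense of distributions. We write $L^rX$
for $L^r([0,T];X(\R^d))$, and $C_wL^2$ for the weakly continuous functions
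with values in $L^2$. The solutions of Leray \cite{Leray} belong to the
energy class $C_wL^2\cap L^2H^1$. This is the class in which both sides of
the energy equality
\begin{equation}\label{ee}
 \|u(t)\|_2^2+2\nu\int_0^t\|\n u\|_2^2\,ds=\|u(0)\|_2^2
\end{equation}
make sense. For $d=2$ every weak solution in the energy class satisfies
\eqref{ee}. It is an old question whether this remains true for $d\geq3$.

The positive results all ask for more regularity. Lions \cite{Lions} proved
\eqref{ee} for $u\in L^4L^4$, and Shinbrot \cite{Shinbrot} for
$u\in L^rL^s$ with $2/r+2/s=1$, $s\geq4$. These conditions do not depend on
the dimension. Conditions of Onsager type were obtained in
\cite{CCFS,CL1}, and Type~I singularities were treated in \cite{LS}.
Shvydkoy \cite{Shv} conjectured that $u\in L^3L^{9/2}$ suffices for $d=3$,
and proved it under a further assumption on $\n u$ away from a H\"older
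curve.

The known counterexamples, on the other hand, have too little regularity.
Those produced by convex integration \cite{BV,CL2}, or by the inverse
cascade of Cheskidov, Dai and Palasek \cite{CDP1}, do not reach $L^2H^1$.
The non-unique Leray solutions of \cite{ABC,HWY,HQSZ} are smooth for $t>0$
and attain their data strongly, so they balance their energy. Cheskidov,
Dai and Palasek \cite[Conjecture 1.5]{CDP2} have conjectured, on the
evidence of a dyadic model, that on $\mathbb T^3$ a solution in the energy
class can gain energy at the initial time, starting from rest. A jump of
this kind was found for a passive scalar by Cheskidov and Liu \cite{CLiu}.
To our knowledge no solution of \eqref{nse}--\eqref{diver} in the energy
class was known to violate \eqref{ee}, in any dimension. We prove the
following.

\begin{theorem}\label{T:main}
Let $d\geq11$, $\nu>0$ and $\gamma>0$. There are $T>0$ and a weak solution
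$u\in C_wL^2\cap L^2H^1$ of \eqref{nse}--\eqref{diver} on $\R^d$ such that
\begin{itemize}
\item[(i)] $\|u(0)\|_2\leq\gamma$, while $\|u(t)\|_2\geq1$ for all
$t\in(0,T]$;
\item[(ii)] $\displaystyle\liminf_{t\to0^+}\int_{|x|<\varrho}|u(x,t)|^2dx\geq1$
for every $\varrho>0$.
\end{itemize}
The solution is axisymmetric without swirl. It is the limit in $C_wL^2$ of
a sequence of global smooth solutions with uniformly bounded energy.
\end{theorem}

Thus the criteria of Lions and Shinbrot cannot be made unconditional in all
dimensions. A Leray solution with datum $u(0)$ differs from $u$, so
uniqueness fails in the energy class. The last assertion shows that the set
of Leray solutions is not closed under weak limits. By (ii) the energy
enters at a point, and not from spatial infinity.

The theorem does not settle the case $d=3$ or the conjectures in
\cite{Shv,CDP2}. Our datum is small but not zero, and our solution is not a
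Leray solution. The dimension is used only to dispose of spent vorticity
before viscosity makes it uncontrollable. The cascade itself works for all
$d\geq3$, and in Section~\ref{S:ext} we use it to produce an atom of energy
for the 3D Euler equation.

Let us describe the mechanism. The solution consists of thin coaxial vortex
rings, arranged in trains whose radii tend to zero. At $t=0$ all the trains
are nearly empty of energy. Each train is charged by a smaller and faster
train that passes through it, and later charges the next larger one. The
losses must be summable, so the transfer has to be almost complete. Two
rings that pass each other exchange nothing, because energy and impulse are
conserved. We therefore place a weak third ring at every crossing point. It
supplies impulse to first order in its strength, whereas its energy is of
second order. The positions of the weak rings are found by Brouwer's
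theorem. Finally, spent rings fly off to infinity, and since all the
vorticity is positive they cannot return.

Several tools are borrowed. The Hamiltonian system for coaxial rings is
Dyson's \cite{Dyson}. Concentration of a ring is deduced from its energy in
\cite{BCM}, and the iteration on the vorticity outside the core is due to
Marchioro and Pulvirenti \cite{MP}. Meyer \cite{Meyer} used near equality
in the Riesz inequality to confine planar vortices for a time that is a
power of the core size. For a single viscous ring see \cite{GS}. One-sided
confinement of positive vorticity is familiar from the half-plane, see
\cite{ILN}. A cascade prepared in the data and tuned at finite depth
appears in \cite{HQSZ}, where it carries the difference of two solutions
rather than energy.

\section{Proof of \thm{T:main}}

By scaling we may take $\nu=1$, and it suffices to prove (i) and (ii) with
a positive constant depending only on $d$ in place of $1$. The letter $C$
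denotes constants that depend only on $d$.

\subsection{Flows without swirl}\label{s:prelim}
Put $m=d-2$. We regard a flow $u=u^re_r+u^ze_z$ as a field on the
half-plane $\Pi=\{r>0\}$, with points $x=(r,z)$ and $y=(r',z')$. From now
on differential operators and integrals are planar, and
$(a,b)^\perp=(-b,a)$. The vorticity $\om=\p_zu^r-\p_ru^z$ obeys
\begin{equation}\label{vort}
 \om_t+\diver(u\om)=\nu\big(\Delta\om+m\,\p_r(\om/r)\big),
\end{equation}
and $u=K\om=\int K(x,y)\om(y)dy$. Here $K=r^{-m}\n_x^\perp G$ and
\[
 G=\frac{(rr')^{m/2}}{2\pi}F(s),\qquad s=\frac{|x-y|}{\sqrt{rr'}},\qquad
 F(s)=\int_0^\pi\frac{\sin^{d-1}\theta\,d\theta}{(s^2+2-2\cos\theta)^{d/2}}.
\]
Indeed, the stream function divided by $r^{m+1}$ is the Newtonian potential
of $\om/r$ in $\R^{d+2}$. For the same reason
\begin{equation}\label{far}
 G=(rr')^{m+1}\calG,\qquad |\n^k\calG|\leq C_k|x-y|^{-d-k},
\end{equation}
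where $\calG$ is even in $r$ and in $r'$. The function $f=-sF'$ satisfies
$0<f\leq C(1+s)^{-d}$. As $s\to0$ we have $f=1+O(s)$ and
$F=\log(1/s)+F_0+O(s)$. Differentiation gives
\begin{equation}\label{kernel}
 K(x,y)=\frac1{2\pi}\Big(\frac{r'}r\Big)^{m/2}
 \Big[-f\,\frac{(x-y)^\perp}{|x-y|^2}+\frac{mF+f}{2r}\,e_z\Big],
 \qquad |K|\leq\frac C{|x-y|}.
\end{equation}
We have $\|u\|_2^2=|S^m|\iint G\om\om$. The integral $\int r^{m+1}\om$ is
conserved, and $\int\om$ decreases at the rate
$(m+1)\nu\int_{r=0}\p_r\om\,dz$.

\begin{lemma}\label{L:basic}
Let $0\leq\om(0)\in C_0^\infty(\Pi)$, with $\|u(0)\|_2\leq C$ and
$\int r^{m+1}\om(0)\leq1$.
\begin{itemize}
\item[(a)] The solution is smooth for all time and depends continuously on
the data.
\item[(b)] Let $w\geq0$ solve the linear equation \eqref{vort} with this
$u$. If $r\leq2$, $t\leq1$ and $B=B(x,r/2)$, then
\[
 w(x,t)\leq Cr^{-C}\Big(\sup_Bw(0)+\sup_{t'\leq t}\int_Bw(t')\Big).
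\]
\item[(c)] If $g(z)>0$ is bounded and $|g'|\leq g$, then
$\int gu^z\om\geq-C\int g\om$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) As long as $u$ is bounded, $\om/r$ solves a linear parabolic equation
in $\R^{d+2}$ with bounded coefficients. So it is non-negative and decays
rapidly. Suppose $u$ becomes unbounded in finite time. As in \cite{KNSS},
rescale about points where $|u|$ is large and at least half of its previous
maximum. The rescaled solutions are bounded with all their derivatives, and
$\int\om$ is invariant. By \eqref{kernel} they converge along a subsequence
to a flow on $t\leq0$ whose vorticity is integrable, uniformly in $t$, and
not zero at $t=0$.

If the axis recedes to infinity, the limit solves a planar
advection-diffusion equation with divergence-free drift. Nash's
$L^1$--$L^\infty$ bound from $t=-\infty$ then shows that it vanishes.
Otherwise $\om/r$ is positive on the axis in the limit, by the strong
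maximum principle. Then the original solution loses a fixed amount of
circulation in arbitrarily short intervals near the blow-up time, which is
impossible. Hence $u$ stays bounded, and (a) follows from the local theory.

(b) The function $\xi=w/r^m$ satisfies
\begin{equation}\label{xi}
 \xi_t+u\cdot\n\xi=\Delta\xi+\frac{3m}r\xi_r+\frac{2m(m-1)}{r^2}\xi .
\end{equation}
We apply Moser's iteration, with respect to $r^mdr\,dz$, to the subsolution
$\max(\xi,\sup_B\xi(0))$. Use cut-offs with $|\n\chi|\leq\lambda\chi^{1/2}$.
If $g$ is a power of the subsolution, the drift term is controlled, in
planar norms, by
\[
 \lambda\int|u|\chi^{3/2}g^2
 \leq\lambda\|u\|_{L^2(B)}\|\chi g\|_6^{3/2}\|g\|_2^{1/2}
 \leq C\lambda r^{-m/2}\|\n(\chi g)\|_2\|g\|_2 ,
\]
where $\|g\|_2$ is taken over the support of $\chi$. So the Caccioppoli
inequality holds with constants polynomial in $\lambda$, $1/r$ and the
exponent. The iteration and the usual lowering of the exponent to $1$
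give (b).

(c) For $r\geq r'$ put $A=\frac f{2\pi}(r'/r)^{m/2}\leq C(r'/r)^{m+1}$. By
\eqref{kernel},
\[
 K^z(x,y)\geq A\Big(\frac1{2r}-\frac{r-r'}{|x-y|^2}\Big),\qquad
 K^z(y,x)\geq A\frac{r-r'}{|x-y|^2}.
\]
Since $g(z')\geq g(z)(1-|z-z'|)$, we get
\[
 g(z)K^z(x,y)+g(z')K^z(y,x)\geq\tfrac12Ag(z)(r^{-1}-1)
 \geq-Cg(z)(r')^{m+1}.
\]
It remains to integrate against $\om(x)\om(y)$ over $r\geq r'$.
\end{proof}

\subsection{The timetable}\label{s:plan}
A ring has a circulation $\kappa>0$, a center $X=(R,Z)$, and a core radius
$a=a(R)$ proportional to $R^{-m/2}$. Put
$\Lambda=\log(R/a)+F_0+\frac14$. The impulse, energy and speed of the ring
are
\[
 I=\frac{\kappa R^{m+1}}{m+1},\qquad e=\frac{\kappa^2R^m\Lambda}{4\pi},\qquad
 U=\frac{de}{dI}=\frac\kappa{4\pi R}\Big(m\Lambda+\frac d2\Big).
\]
For large $\Lambda$ the speed decreases as the energy increases.

We choose constants $1\ll N_1\ll N_2\ll N_3\ll N_4\ll n_0$ in this order,
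with $N_1\in\frac14+\mathbb Z$. To each generation $n\geq n_0-1$ we attach
\[
 \ell=e^{-n^2},\quad \rho=\ell^{1/100},\quad \e=\ell^{11/10},\quad
 q=e^{2n},\quad M=\lceil q^{N_1}\rceil,\quad L=q^{N_3},
\]
adding the subscript $n$ when needed. We write $a\asymp b$ if
$n^{-C}\leq a/b\leq n^C$. We write $a\lesssim b$ if $a\leq q^{C'}b$, where
$C'$ may depend on $N_1,\dots,N_4$. Any power of $\ell$ dominates such
factors. In a statement about two rings, $\ell$, $q$, $M$ and $L$ refer to
the finer generation unless we say otherwise.

The train $\calB_n$ consists of $M$ rings with the same $\kappa$ and
$a(R)$, fixed by requiring $a=\e\ell$ and $e=1/M$ at $R=\ell$. Let $U_n$ be
the speed at this radius. Then $U_n^2\ell^d\asymp1/M$ and
$U_{n+1}\asymp q^{d/2}U_n$. Put
\[
 h=L\ell/U_n,\qquad t_n=M^8h,\qquad c=q^{2+5d/2}U_n/M,\qquad
 z_n=\sum_{k>n}U_k(t_{k-1}-t_k).
\]
Note that $z_n\asymp U_{n+1}t_n$ and $z_{n-1}\asymp qz_n$. We now prescribe
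for each ring a polygonal path $Z^*(t)$ and a piecewise constant impulse
$I^*(t)$.

\emph{The grids.} At stage $n$ the rings $\rA_1,\dots,\rA_{M'}$ of
$\calB_{n+1}$, where $M'=M_{n+1}$, overtake the rings $\rB_1,\dots,\rB_M$
of $\calB_n$. Let $\tilde e=e-cI$. Lower $\tilde e$ for a ring of
$\calB_{n+1}$ in $M$ equal steps, from its value at $R=\ell_{n+1}$ to
$n^{-4}/M'$. Call the successive speeds $\alpha_0<\dots<\alpha_M$. Raise
$\tilde e$ for a ring of $\calB_n$ in $M'$ steps of the same size, ending
at $R=\ell_n$. Call the speeds $\beta_0>\dots>\beta_{M'}$. The second ring
starts with energy $(1+o(1))n^{-4}/M$, and $\alpha_l\asymp U_{n+1}$,
$\beta_k\asymp U_n$. The rings $\rA_k$ and $\rB_l$ are to meet at the
\emph{node} $(t_{kl},z_{kl})$, where $z_{11}=z_n$ and
\[
 t_{kl}=t_n+(k+M^2l)h,\qquad z_{k+1,l}-z_{kl}=\beta_kh,\qquad
 z_{k,l+1}-z_{kl}=\alpha_lM^2h .
\]

\emph{The paths.} The ring $\rB_l$ runs through its nodes of stage $n$.
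It then goes straight to the grid of stage $n-1$, and runs through it as
the ring $\rA_{M+1-l}$. The connecting segment has slope
$U_n(1+O(q^CM^{-5}))$. This slope decreases with $l$, because consecutive
rings leave at a distance of at least $M^2L\ell$ and arrive at a distance
of at most $q^CL\ell$.

On the connecting segment $I^*$ is the impulse whose speed equals the
slope. After its last node $\rA_k$ is given the speed
$\alpha_M(1-kM^{-8})$. Between these two states its $\tilde e$ drops by the
same amount at each node. At the node $(k,l)$ the ring $\rB_l$ gains the
amount of $\tilde e$ that $\rA_k$ loses. This determines the impulses of
$\rB_l$ backward in time. Inside the grids the speed $U(I^*)$ agrees with
the slope up to a factor $1+O(q^CM^{-5})$. Before the first node and after
the last one, the path is straight with slope $U(I^*)$. So the paths of a
train converge before its first grid and diverge after its second.

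\emph{The weak rings.} At a node $\rA_k$ and $\rB_l$ together gain an
impulse $\delta_{kl}\asymp1/(M^2U_n)$ and the energy $c\,\delta_{kl}$. We
add a ring $\rC_{kl}$ that loses exactly these amounts. Initially it has
$a/R=\e$ and impulse $\delta_{kl}/\eta$, where $\eta=q^{-2}+\iota M^{-8}$
and $\iota\leq MM'$ is the rank of the node in time. With $I$ and $a/R$
fixed the energy is proportional to $R^{-d}$. Hence exactly one radius
gives the right loss of energy, and it satisfies $R\asymp q^{-5/2}\ell$.
The speeds before and after the node are $c\,\sigma_-(\eta)$ and
$c\,\sigma_+(\eta)$. The functions $\sigma_\pm$ depend only on $n$, and
\[
 \sigma_\pm(0)=1,\qquad \sigma_\pm'=\pm\frac{1+o(1)}{2(m+1)}.
\]
The path of $\rC_{kl}$ passes through the node with these slopes. These
rings form the train $\calC_n$.

Put $S_n(t)=L\ell+M^{-10}U_nt$. The timetable has four properties.
\begin{itemize}
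\item[(P1)] In $\calB_n$ we have $R\asymp\ell$ and $U\asymp U_n$. In
$\calC_n$ we have $R\asymp q^{-5/2}\ell$ and $U\asymp c$. Rings of
different trains differ in radius, and in speed, by a factor of at least
$q^{1/5}$. Always $n^2\leq\Lambda\leq2n^2$.
\item[(P2)] Two paths of one train of generation $n$ are at least
$S_n(t)/8$ apart.
\item[(P3)] If paths of three different trains meet, up to a relative error
$1/M$, then the trains are $\calB_{n+1}$, $\calB_n$, $\calC_n$ for some $n$.
\item[(P4)] The final speeds of any two rings differ by a factor of at
least $1+M^{-9}$.
\end{itemize}
Property (P1) uses $N_1\in\frac14+\mathbb Z$, and (P4) is clear. For
$\calB_n$ it suffices to check (P2) at the vertices of the paths and after
the last one. Consecutive nodes differ by $(\Delta t,\Delta z)$ with
$\Delta t\geq h$ and $\Delta z\geq U_n\Delta t$. So consecutive paths of
$\calC_n$ are at least $\frac12\Delta z+C^{-1}cM^{-8}|t-t_{kl}|$ apart,
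which gives (P2) for them.

To prove (P3), note that the paths of generation $n$ start at
$(1+o(1))z_n$. Let the slowest of the three trains be of generation $n$. By
(P1) it has hardly moved, so the meeting is near $z_n$. A train of another
generation is there only if its speed is $\asymp z_n/t$, and at most one
train has such a speed. So the other two are $\calB_n$ and $\calC_n$. These
meet only for $t\asymp t_n$, and then $z_n/t\asymp U_{n+1}$.

A ring $j$ with final speed $V_j$ is called \emph{active} until the time
$\tau_j=V_j^{-1+1/(25d)}$, and \emph{retired} afterwards. Up to factors
$\lesssim1$ it retires at $z=\ell^{-1/50}$, long after its last node. We
have $\tau_j\leq\ell$ and $\sum_j\tau_j\leq1$.

\subsection{Finite cascades}\label{s:finite}
Let $T=2t_{n_0}$ and fix $N>n_0$. We keep the trains $\calB_n$ and
$\calC_n$ with $n_0\leq n<N$. We also keep $\calB_N$, which starts already
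charged, on the backward extensions of its connecting segments. All the
estimates below are independent of $N$.

To each node we attach three parameters
$\vartheta_1,\vartheta_2,\vartheta_3\in[-1,1]$. The initial vorticity
$\om_j(0)$ of a ring is the uniform density of mass $\kappa$ on the disc of
radius $a$ about its planned center, mollified at the scale $\e a$. For the
weak ring of a node we shift the disc by $\vartheta_2L\ell/(2M)$ in the
$z$-direction. Let $u=u^N$ be the solution with initial vorticity
$\sum_j\om_j(0)$. Then $\om=\sum_j\om_j$, where each $\om_j$ solves the
linear equation \eqref{vort} and is positive for $t>0$.

By (P2) the interaction energy inside a train is negligible. The initial
energy is therefore $O(n^{-4})$ for $\calB_n$ with $n<N$, and $O(q^C/M)$
for $\calC_n$. Hence
\begin{equation}\label{data}
 u^N(0)=u'+u'',\qquad \|u'\|_2\leq C/n_0,\qquad \|u''\|_2\leq C,
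\end{equation}
where $u''$ is the field of $\calB_N$. The total impulse is small, so
Lemma~\ref{L:basic} applies.

For a ring $j$ of generation $n$ let $\chi_j$ be a cut-off equal to $1$ on
$\{\ell^2\leq r\leq\frac12,\ |z|\leq1/\ell\}$ and supported in
$\{\ell^2/2\leq r\leq1,\ |z|\leq2/\ell\}$. We define the center
$X_j=(R_j,Z_j)$ by
\[
 \kappa_jR_j^{m+1}=\int r^{m+1}\chi_j\om_j,\qquad
 \int r^{m/2}(z-Z_j)\chi_j\om_j=0 .
\]
The quantities $I_j$, $e_j$, $U_j$ are the corresponding functions of $R_j$.

Consider a node with rings $\rA,\rB,\rC$, and put $h'=M^{-5/4}h$. Its
\emph{window} is the interval $|t-t_{kl}|\leq2h'$. All windows are
disjoint. With $t_*=t_{kl}+\vartheta_1h'$ define
\begin{align*}
 \calF_1&=Z_\rA(t_*)-Z_\rB(t_*),\\
 \calF_2&=Z_\rC(t_*)-Z_\rB(t_*)-\vartheta_3R_\rB(t_*),\\
 \calF_3&=I_\rB^*(t_{kl}+0)-I_\rB(t_*+h').
\end{align*}
Collecting all nodes, we obtain a continuous map $\calF(\vartheta)$ on a
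cube. By Brouwer's theorem the nearest point projection of
$\vartheta-\calF(\vartheta)$ onto the cube has a fixed point. We fix
$\vartheta$ to be this point. Then for each coordinate
\begin{equation}\label{brouwer}
 \calF_i=0,\qquad\text{or}\qquad
 |\vartheta_i|=1\ \text{ and }\ \vartheta_i\calF_i<0 .
\end{equation}

Call two rings \emph{related} if their generations differ by at most $N_2$.
Call them \emph{close} if they are related and
$D_{ij}=|X_i-X_j|<L^{1/2}\ell$.

\begin{proposition}\label{P:main}
For $0\leq t\leq T$ the active rings have the following properties.
\begin{itemize}
\item[(H1)] $|\log(I_j/I_j^*)|\leq\frac1{10}$ and
$|Z_j-Z_j^*|\leq S_n(t)/M$.
\item[(H2)] $\kappa_j-\int_{B(X_j,\rho\ell)}\om_j\leq(\ell t)^{N_4}$.
\item[(H3)] No ring is close to two others, unless the three are the rings
of a node and $t$ is in its window.
\end{itemize}
\end{proposition}

These statements hold for small $t$, since the left side of (H2) vanishes
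to infinite order at $t=0$. In the next three subsections we assume them on
an interval $[0,t^\sharp]$ and improve each of them strictly. The
proposition then follows by continuity.

\subsection{Retired rings do not return}\label{s:retired}
Put $y_j=(1-M^{-9}/(100d))V_j\tau_j$. By (P4) and (H1) we have
$Z_j(\tau_j)\geq y_j+1/\rho$, while all slower rings stay in
$z\leq y_j-1/\rho$ as long as they are active. Here $M$ and $\rho$ belong
to the ring $j$. The thresholds $y_j$ decrease in the order of retirement.

Let $j$ be the last ring retired by the time $t$, and let
$\varphi=1/(1+e^{z-y_j})$. Since $|\varphi''|\leq|\varphi'|$,
Lemma~\ref{L:basic}(c) gives
\[
 \frac d{dt}\int\varphi\om\leq\int(\varphi'u^z+\varphi'')\om
 \leq C\int|\varphi'|\om .
\]
Let $\mu(t)$ be the sum of $\int\varphi\om_i$ over the retired rings. The
active rings have total circulation at most $\ell^{-C}$, and
$t\geq\ell^C$. By (H2) their contribution to $\int\varphi\om$ differs from
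a constant by at most $2t^{N_4}$. Their contribution to
$\int|\varphi'|\om$ is at most $2t^{N_4}$. At the time $\tau_j$ the
quantity $\mu$ increases by at most $2\tau_j^{N_4}$. Summing over the
intervals between retirements, we get
\[
 \mu(t)\leq C\sum_{\tau_j\leq t}\tau_j^{N_4}+Ct^{N_4}+C\int_0^t\mu .
\]
Hence $\mu(t)\leq Ct^{N_4-1}$. So, apart from a mass $Ct^{N_4-1}$, the
retired vorticity is at distance at least $3$ from all active rings.

\subsection{The cores}\label{s:cores}
For two active rings put
\[
 \theta_{ij}=\big(\max(R_i,R_j)/D_{ij}\big)^d,\qquad W_{ij}=I_i/D_{ij}^d .
\]
By (P1), (P2) and (H1) we have $D_{ij}\geq\frac12\max(R_i,R_j)$ and
\[
 \int\theta_{ij}\,dt\lesssim\max(R_i,R_j)/\max(U_i,U_j).
\]
Fix an active ring $j$ of generation $n$. The impulses $I_i$ decay
superexponentially with the generation, whereas $U_n$ and $U_n\ell_n$
grow. Therefore
\begin{equation}\label{Wsum}
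 \sum_iW_{ij}\lesssim U_n,\qquad \sum_i\int W_{ij}\,dt\lesssim\ell .
\end{equation}

\emph{The surrounding field.} Let $\zeta$ be a cut-off equal to $1$ on
$[-1,1]$ and supported in $[-2,2]$. On $B(X_j,R_j/10)$ we write
$u=K(\chi_j\om_j)+v+v'$, where $v=r^{-m}\n^\perp\Psi$ and
\[
 \Psi(x)=\sum_{i\neq j\text{ active}}\zeta(Z_i-Z_j)
 \int G(x,y)\,\zeta\Big(\frac{20|y-X_i|}{R_i}\Big)\om_i(y)\,dy .
\]
By Lemma~\ref{L:basic}(b) and the bound on the impulse, $\om\leq\ell^{-C}$
for $\ell^2/4\leq r\leq2$. Hence $|u|\leq\ell^{-C}$ on the support of
$\chi_j$. The field $v'$ is generated by a mass $C\ell^{N_4-1}$ and by
vorticity at distance at least $\frac12$. So $|v'|\leq C$, by \eqref{far}
and \eqref{kernel}.

For the same reasons the part of $\om_j$ outside $B(X_j,\rho\ell)$
contributes only a high power of $\ell$ to the computations below. This
includes all terms in which a derivative falls on $\chi_j$ or on a cut-off
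around the core. We omit such terms.

By Lemma~\ref{L:basic}(b) and (H2), $\om_j\leq\ell^{N_4-C}$ on the line
$r=\ell^2$. The maximum principle for \eqref{xi} in $r\geq\ell^2$ shows
that the supremum of $\om_j/r^m$ there grows at most by the factor
$\exp(C\tau_j\ell^{-4})\leq1+\e$.

We now measure lengths in units of $\ell$ and circulation in units of
$\kappa_j$. We drop the index $j$, and let $O(\cdot)$ have the meaning of
$\lesssim$. In these units $\nu\lesssim\ell^{m/2}$,
$\tau\lesssim\ell^{-1.02}$ and $|v'|\lesssim\ell^{d/2}$. Since $d\geq11$,
\begin{equation}\label{numbers}
 \e\tau\lesssim\rho^7,\qquad \nu\tau\lesssim\e^3,\qquad |v'|\lesssim\e^3 .
\end{equation}
Let $w$ be the restriction of $\om_j$ to $B(X,\rho)$. We have shown that
\begin{equation}\label{density}
 w\leq(1+O(\e))\frac{(r/R)^m}{\pi a^2}.
\end{equation}
In particular $\int|\log|x-y||\,w(y)dy\lesssim1$ on $B(X,\rho)$,
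$|Kw|\lesssim\e^{-1}$, and $\int w^2\lesssim\e^{-2}$. For
$x,y\in B(X,\rho)$, \eqref{kernel} gives
\begin{equation}\label{symm}
 |K(x,y)\cdot\n\phi(x)+K(y,x)\cdot\n\phi(y)|
 \lesssim\|\n^2\phi\|_\infty+\|\n\phi\|_\infty\,|\log|x-y||.
\end{equation}
With \eqref{Wsum} this yields $|\frac d{dt}\int\phi\chi\om_j|\lesssim
\|\phi\|_{C^2}$. The self-induced field does not change the impulse, so
also $\int|\dot I|dt\lesssim1$.

These two bounds hold for every ring $i$ in its own units. Apply them to
\[
 (r')^{m+1}\calG(x,y)=(r')^{m+1}\calG(x,X_i)
 +(r')^{m+1}\big(\calG(x,y)-\calG(x,X_i)\big).
\]
In the original units, the part of $v$ due to the ring $i$ is of size
$W_{ij}$ and smooth on the scale $R_j$. Its time derivative is of size
$D_{ij}^{-d}\big(|\dot I_i|+I_i(U_i+U_j)/D_{ij}\big)$, up to a power of
$q$. For a finer ring this integrates to $I_iR_j^{-d}$. For a coarser ring
it is at most $W_{ij}U_j/R_j$. Summing as in \eqref{Wsum}, we obtain in the
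new units
\begin{equation}\label{Psi}
 \|\Psi\|_{C^3}\lesssim1,\qquad \int b\,dt\lesssim1,\qquad
 \text{where }b=\|\Psi\|_{C^3}+\|\Psi_t\|_{C^2}.
\end{equation}

\emph{Concentration.} Define the energy, its deficit, and the spread of the
core by
\[
 E=\frac12\iint G\,(\chi\om_j)(\chi\om_j),\qquad
 \calD=\Lambda-\frac{4\pi E}{R^m},\qquad \delta=\int|x-X|\,w .
\]
We have $\e\lesssim\delta\leq\rho$ and $\calD(0)=O(\e)$. Suppose that
$|\calD|\leq1$. Let $Q(w)=\iint\log\frac a{|x-y|}\,w\,w$. The expansion of
$F$ gives $Q(w)=\frac14-\calD+O(\delta)$.

By \eqref{density}, $\int\log_+\frac a{|x-y|}\,w(y)dy\leq1$ for all $x$.
Since $Q(w)>-1$, there is a point $x_0\in B(X,\rho)$ with
$\int\log_+\frac{|y-x_0|}a\,w(y)dy\leq2$. So the mass outside
$B(x_0,e^8a)$ is at most $\frac14$, and $|x_0-X|\lesssim\delta$. Split
$w=w_1+w_2$ into the parts inside and outside $B(x_0,2e^8a)$, and put
$\mu=\int w_2$. On the support of $w_2$ the potentials of $w$ and $w_1$
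with kernel $\log\frac a{|x-y|}$ are both at most $-1$. Hence
$Q(w)\leq Q(w_1)-2\mu$. By the Riesz rearrangement inequality, a uniform
disc maximizes $Q$ for given mass and maximal density. Thus
\[
 Q(w_1)\leq(1-\mu)^2\big(\tfrac14-\tfrac12\log(1-\mu)\big)+O(\delta)
 \leq\tfrac14+\mu+O(\delta).
\]
It follows that $\mu\leq\calD+O(\delta)$. The definition of $X$ gives
$\delta\lesssim\e+\mu\rho$. Therefore
\begin{equation}\label{conc}
 \delta\lesssim\e+\rho|\calD| .
\end{equation}

\emph{Motion of the center.} For $\phi=r^{m/2}(z-Z)$ the singular terms of
\eqref{kernel} combine into an isotropic expression. This is the reason for
the weight $r^{m/2}$. Indeed,
\begin{multline*}
 \tfrac12\big(K(x,y)\cdot\n\phi(x)+K(y,x)\cdot\n\phi(y)\big)\\
 =\frac{R^{m/2}}{4\pi R}\Big(mF+\frac d2\Big)\big(1+O(|x-X|+|y-X|)\big).
\end{multline*}
Put $\bar U=\frac1{4\pi R}\big(m(\Lambda-\calD)+\frac d2\big)$.
Differentiating the definition of $X$, we find
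\begin{equation}\label{center}
 \dot Z=\bar U+v^z(X)+O(\delta),\qquad
 \dot R=v^r(X)+O(\delta\|\Psi\|_{C^2}+\e^3).
\end{equation}

Let $\psi$ be the stream function of $\chi\om_j$. Then
$v\cdot\n\psi=-K(\chi\om_j)\cdot\n\Psi$. So with
$\Theta=\int\Psi\om_j-\Psi(X)=O(\delta)$, the integral being cut off around
the core,
\begin{align*}
 \frac d{dt}(E+\Theta)
 &=\int\Psi_t\om_j-\Psi_t(X)-\dot X\cdot\n\Psi(X)+O(\e^2+\nu\e^{-2})\\
 &=\bar UR^m\dot R+O(b\delta+\e^2+\nu\e^{-2}).
\end{align*}
Since $R\,d\Lambda/dR=d/2$, the main terms cancel in the derivative of
$\tilde\calD=\calD-4\pi\Theta/R^m$, and
\[
 \frac d{dt}\tilde\calD=m(\calD-\tilde\calD)\frac{\dot R}R
 +O(b\delta+\e^2+\nu\e^{-2})=O(b\delta+\e^2+\nu\e^{-2}).
\]
By \eqref{numbers} and \eqref{Psi}, $|\calD|\lesssim\e+\sup\delta$.
Together with \eqref{conc} and continuity this proves
\begin{equation}\label{thin}
 |\calD|+\delta\lesssim\e .
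\end{equation}

\emph{Confinement.} Let $y=x-X$ and $u^0=K(x,X)$. Let $\Sigma$ be the
traceless symmetric part of $\n v(X)$. Put
\begin{gather*}
 \Phi_0=\frac{2\pi}{R^m}\Big(G(x,X)-U\,\frac{r^{m+1}-R^{m+1}}{m+1}\Big),\\
 \Phi=\Phi_0-\frac d2\log R+\pi\,y^\perp\cdot\Sigma y .
\end{gather*}
On $B(X,\rho)$ we have $\Phi=\log(R^{-m/2}/|y|)+F_0+o(1)$. Moreover,
\[
 (u^0-Ue_z)\cdot\n\Phi_0=0,\qquad \n\Phi_0=-\frac y{|y|^2}+O(1),\qquad
 \p_R\Phi_0=\frac1R+O(|y|),
\]
the last derivative being taken at fixed $y$. Using $\diver v=-mv^r/r$, we
compute
\begin{align*}
 (v(x)-v(X))\cdot\n\Phi_0
 &=\frac{mv^r(X)}{2R}-\frac{y\cdot\Sigma y}{|y|^2}+O(b|y|),\\
 u^0\cdot\n(\pi\,y^\perp\cdot\Sigma y)&=\frac{y\cdot\Sigma y}{|y|^2}+O(b|y|).
\end{align*}
Since $\frac m2+1-\frac d2=0$, \eqref{center} and \eqref{thin} give
\begin{equation}\label{barrier}
 (\p_t+u\cdot\n)\Phi=(Kw-u^0)\cdot\n\Phi+O(b|y|+\e/|y|).
\end{equation}

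Let $\phi_k$ be a smooth function of $\Phi$ that equals $0$ for
$\Phi\geq\log\rho^{-2}-k$ and $1$ for $\Phi\leq\log\rho^{-2}-k-1$. Extend
it by $1$ outside $B(X,\rho)$, and put $\mu_k=1-\int(1-\phi_k)\om_j$. We
use a fixed number of levels $k$. So $|y|$ equals $\rho^2$, up to powers of
$q$, on the annulus where $\phi_k$ varies. Also $\mu_k(0)=0$.

Let $w'$ be the part of $w$ outside the disc with half the inner radius of
this annulus. By \eqref{thin} its mass is $\lesssim\e\rho^{-2}$, and
$|Kw-u^0-Kw'|\lesssim\e\rho^{-4}$ on the annulus. We estimate the term
$\int w'Kw'\cdot\n\phi_k$ by \eqref{symm} and \eqref{density}. One of the
two points must lie in the annulus, whose mass is at most $\mu_{k-1}$. In
this way \eqref{barrier} gives
\[
 \dot\mu_k\lesssim(\e\rho^{-6}+b\rho^2+\nu\rho^{-4})\,\mu_{k-1}.
\]
By \eqref{numbers} and \eqref{Psi} the coefficient has integral
$\lesssim\rho$. Hence $\mu_k\leq\rho^{k/2}$.

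For very small $t$ we run the same iteration with fixed concentric cut-offs
and the bound $|u|\leq\ell^{-C}$. It shows that the mass missing from
$B(X,\rho)$ is also at most $(\ell^{-C}t)^k$. For $k$ large in terms of
$N_4$ the two bounds together improve (H2).

\subsection{Collisions}\label{s:coll}
We return to the original units. Let
$H=\sum e_j+\sum_{i<j}H_{ij}$, with
$H_{ij}=\kappa_i\kappa_jG(X_i,X_j)$ and the sums over active rings.
Replacing the core $i$ by its center changes its field by
$\lesssim\rho_iW_{ij}$. The bounds \eqref{Wsum} gain a factor $\rho_j$ when
the weights $\rho_i$ are inserted. So \eqref{center} and \eqref{thin} give
\begin{equation}\label{ode}
 \Big|\dot Z_j-\frac{\p H}{\p I_j}\Big|\leq\rho^{1/2}U_j,\qquad
 \int\Big|\dot I_j+\frac{\p H}{\p Z_j}\Big|\frac{dt}{I_j}\leq\rho^{1/2}.
\end{equation}
These errors are smaller than any power of $1/q$. By \eqref{far} the ring
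$i$ contributes $O(W_{ij})$ to $\dot Z_j$ and $O(W_{ij}/D_{ij})$ to
$\frac d{dt}\log I_j$. Also $W_{ij}\leq C\theta_{ij}U_i/\Lambda_i$. Here
and below $O(\cdot)$ has its usual meaning.

\emph{Distant interactions.} Related rings that are not close have
$\theta_{ij}\leq L^{-4/3}$. By (P1), (P2) and (H1) their distance grows
linearly after a time $M^Cq^{CN_2}h$. So the times when they are not close
contribute at most $L^{-1/4}$ to $\int W_{ij}dt/R_j$. The rings unrelated
to $j$ induce a total velocity of at most $M^{-50}U_j$.

Hence, by (H3), while two rings are close $Z_i-Z_j$ is monotone, with speed
$(1+o(1))\max(U_i,U_j)$. The only exception is the pair $\rB,\rC$ of a
node, for which $\rA$ adds a displacement $O(R_\rA)=o(R_\rB)$. Thus related
rings of different trains satisfy
\begin{equation}\label{transv}
 \int\theta_{ij}\,dt\leq C\max(R_i,R_j)/\max(U_i,U_j).
\end{equation}
Consequently a ring of generation $n$ is displaced by at most $M^C\ell$ by
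all related rings together. Its velocity never exceeds $M^CU_n$. So
\eqref{transv} holds for unrelated rings as well, with $M^C$ in place of
$C$. For such rings $\int W_{ij}dt/R_j\leq M^C(\ell/\ell')^{1/2}$, where
$\ell<\ell'$ are their scales. Since $N_2\gg N_1$, we conclude that for
every $j$
\begin{equation}\label{distant}
 \sum_i\int_{\{i,j\text{ not close}\}}W_{ij}\,\frac{dt}{R_j}\leq M^{-50}.
\end{equation}

\emph{Binary encounters.} For related rings of different trains let
$\pi_{ij}$ be the small solution of
\[
 e_j(I_j+\pi_{ij})+e_i(I_i-\pi_{ij})=e_j(I_j)+e_i(I_i)+H_{ij}.
\]
It exists because the speeds differ by a large factor. It satisfies
$|\pi_{ij}|\leq C\theta_{ij}\min(I_i,I_j)/\Lambda$, and the same bound
holds after applying $I_i\p_{I_i}$, $I_j\p_{I_j}$ or $D_{ij}\p_{Z_j}$. The
quantity $I_j+\pi_{ij}$ is a function of the impulse and the energy of the
pair. So it is conserved by the two-ring system.

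Put $J_j=I_j+\sum_i\pi_{ij}$. By (H3), $J_j=I_j(1+O(1/\Lambda))$. The
derivative of $\log J_j$ consists of the errors in \eqref{ode}, terms
covered by \eqref{distant}, and terms
\[
 O\big(\theta_{ij}(W_{ki}/R_i+W_{kj}/R_j)\big)
\]
that involve a third ring $k$. Unless one of the three rings is close to
the other two, each such product has a factor from a pair that is not
close. A ring has at most $M^3$ related rings, and the jumps of $J_j$ when
they retire are negligible. Hence:
\begin{equation}\label{elastic}
 \text{outside triple encounters of $j$, the total variation of $\log J_j$
 is at most $M^{-40}$.}
\end{equation}

We now prove by induction over the windows that, outside its own windows,
each ring satisfies
\begin{equation}\label{improved}
 |\log(J_j/I_j^*)|\leq M^{-30},\qquad
 |Z_j-Z_j^*-\text{initial shift}|\leq M^{-3/2}S_n(t).
\end{equation}

\emph{A node.} Assume \eqref{improved} at the beginning of a window. By
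\eqref{transv} the three impulses change by factors $1+O(1/\Lambda)$ during
the window. The position errors grow by at most $q^CU_nh'$, which is much
less than $L\ell/M$. So (H1) is improved inside the window, whether or not
the window ends before $t^\sharp$. Suppose that it does.

The difference $Z_\rA-Z_\rB$ starts at $-(2+o(1))U_\rA h'$ and increases
with speed $(1+o(1))U_\rA$. Thus $\vartheta_1\calF_1>0$ if
$|\vartheta_1|=1$. If $|\vartheta_2|=1$, the shift dominates the other
terms of $\calF_2$, and $\vartheta_2\calF_2>0$. By \eqref{brouwer},
$\calF_1=\calF_2=0$.

At the times $t_*\pm h'$ no two of the three rings are close. By
\eqref{distant} the impulse and the energy of the triple are nearly
conserved between these times. Writing $[\,\cdot\,]$ for the increment, we
have
\begin{equation}\label{cons}
 [I_\rA+I_\rB+I_\rC]=O(M^{-40}I_\rB),\qquad
 [e_\rA+e_\rB+e_\rC]=O(M^{-40}e_\rB).
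\end{equation}
Since $U_\rA\gg U_\rB\gg U_\rC$, it follows that
\begin{equation}\label{exch}
 [I_\rB]=-(1+o(1))[I_\rC]+O(M^{-40}I_\rB).
\end{equation}

Let us compute $[I_\rC]$ when $|\vartheta_3|=1$. Put $\epsilon_0=q^{-4/3}$.
The ratios $W_{\rA\rB}/U_\rB$ and $W_{\rB\rA}/U_\rA$ are at most
$n^Cq^{-d/2}$. The relative effect of $\rC$ on $\rA$ and $\rB$ is at most
$q^C/M$. So for $i=\rA,\rB$ the radius $R_i$ and the velocity $\dot Z_i$
are constant up to factors $1+O(\epsilon_0)$. Freeze $R_i$, $I_i$ and
$U_i$, and put $x_i=Z_\rC-Z_i$. The velocity induced by the ring $i$ on the
axis is
\[
 v_i(x_i)=\mathrm{const}\cdot I_i\,(R_i^2+x_i^2)^{-d/2},\qquad
 0<v_i\leq CU_i/\Lambda .
\]
Since $\calG$ is even in $r$ and $R_\rC/R_\rA\asymp q^{-3/2}$, we have
\begin{align*}
 \dot x_\rA&=-U_\rA+v_\rA+O(\epsilon_0U_\rA),\\
 \dot x_\rB&=-U_\rB+v_\rB+(1+O(\epsilon_0))v_\rA+O(\epsilon_0U_\rB),\\
 \tfrac d{dt}\log I_\rC&=-v_\rA'-v_\rB'+\text{a term of $L^1$-norm
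 }O(\epsilon_0).
\end{align*}
Differentiate $\log\big(I_\rC(U_\rA-v_\rA)(U_\rB-v_\rB)\big)$. The terms
$v_\rA'$ and $v_\rB'$ cancel, and we get
\[
 [\log I_\rC]=-\int\frac{v_\rB'\,v_\rA}{U_\rB-v_\rB}\,dt+O(\epsilon_0).
\]
Here $\int v_\rA dt\asymp R_\rA$. All but a fraction $o(1)$ of this
integral comes from the times $|t-t_*|\leq q^{1/2}R_\rB/U_\rA$. At these
times $x_\rB=(\vartheta_3+o(1))R_\rB$. Therefore
\[
 \vartheta_3[\log I_\rC]\asymp R_\rA/R_\rB\asymp q^{-1}.
\]
The planned gain of $I_\rB$ is only $(1+o(1))q^{-2}I_\rC$. By \eqref{exch}
we obtain $\vartheta_3\calF_3>0$. So \eqref{brouwer} gives $\calF_3=0$,
that is, $\rB$ leaves the node with exactly the planned impulse.

\emph{Errors in the impulses.} By \eqref{elastic} and what we have just
proved, $\rB$ and $\rC$ enter each node with relative errors $O(M^{-40})$.
Let $x$ and $x'$ be the errors of $I_\rA$ before and after the node. The
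timetable conserves impulse and energy exactly. Subtracting it from
\eqref{cons} and eliminating the error of $I_\rC$, we get
\[
 (U'-\bar c)\,x'=(U''-\bar c)\,x+O(M^{-40}e_\rB).
\]
Here $\bar c$, $U''$ and $U'$ are mean values of the speed of $\rC$ and of
the speeds of $\rA$ before and after the node. First this shows that
$|x'|\leq M^{-29}I_\rA$. Then $U'\geq U''$, because the planned speed
increases by a factor of at least $1+1/(CM)$. Hence
$|x'|\leq|x|+q^CM^{-40}I_\rA$. So after all its nodes $\rA$ has a relative
error of at most $M^{-38}$, and $\rC$ leaves its node with one of at most
$M^{-35}$. This proves the first half of \eqref{improved}.

\emph{Errors in the positions.} The difference between the planned speeds
and the slopes in the grids causes an error $q^CM^{-2}L\ell$. The errors in
the impulses cause $M^{-29}U_nt$. The encounters cause at most
$L^{2/3}\ell$, by \eqref{transv} and \eqref{distant}. Up to the end of
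stage $n$ all this is at most $E_n=q^CM^{-2}L\ell$ for the trains involved.

It remains to account for the fact that the speeds change at $t_*$ instead
of $t_{kl}$. If $E_\rA$ and $E_\rB$ are the position errors at the
beginning of the window, then
$|t_*-t_{kl}|\leq C(E_\rA+E_\rB+E_n)/\alpha_l$. So the node increases
$E_\rA$ and $E_\rB$ by at most
\[
 C\,\frac{\alpha_l-\alpha_{l-1}}{\alpha_l}(E_\rA+E_\rB+E_n)
 \quad\text{and}\quad
 C\,\frac{\beta_{k-1}-\beta_k}{\alpha_0}(E_\rA+E_\rB+E_n),
\]
respectively. We have $\alpha_M/\alpha_0\leq n^C$ and
$C\beta_0/\alpha_0\leq1/q$. Let $X_n$ and $Y_n$ be the largest values of
$E_\rA$ and $E_\rB$ so far in stage $n$, with $Y_N=0$. Then
\[
 X_n\leq n^C(Y_{n+1}+Y_n+E_n),\qquad Y_n\leq E_n+(X_n+Y_n+E_n)/q .
\]
By induction $Y_n\leq2E_n$ and $X_n\leq n^CE_n$. For a weak ring the effect
is at most $c\,h'\leq E_n$. This proves \eqref{improved} and improves (H1).

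Finally, suppose that a ring is within $2L^{1/2}\ell$ of two related rings.
By (P2), (P3) and (H1) the three are some $\rA_k$, some $\rB_l$, and a weak
ring of the same stage. By (H1), $|t-t_{kl}|\leq q^Ch/M$. So the weak ring
is $\rC_{kl}$, by (P2). If $|t-t_{kl}|\geq2h'$, then \eqref{improved} gives
$|Z_\rA-Z_\rB|\geq U_\rA h'$, a contradiction. This improves (H3) and
proves Proposition~\ref{P:main}.

\subsection{Passage to the limit}\label{s:limit}
The smooth solutions $u^N$ are bounded in $L^\infty L^2\cap L^2H^1$. By the
standard compactness argument a subsequence converges, in $C_wL^2$ and
strongly in $L^2_{\mathrm{loc}}$, to a weak solution $u$ in the energy
class. The impulse of $\calB_N$ tends to zero, so the field $u''$ in
\eqref{data} tends to zero weakly. Thus $\|u(0)\|_2\leq C/n_0$.

Let $0<t\leq T$, say $2t_{n+1}\leq t\leq2t_n$, and let $N>n$. The rings of
$\calB_n$ and $\calB_{n+1}$ are active at time $t$, and their planned
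energies add up to $1+o(1)$. They lie in a compact subset of $\Pi$ that is
independent of $N$ and within distance $n^Cz_n$ of the origin. Let
$0\leq\chi\leq1$ be a cut-off for this set, and let
$\tilde u^N=K(\chi\om^N(t))$. By (H1), \eqref{thin} and the positivity of
$G$ and $\om^N$,
\[
 \langle u^N(t),\tilde u^N\rangle_{L^2(\R^d)}
 \geq\|\tilde u^N\|_2^2\geq|S^m| .
\]
By Lemma~\ref{L:basic}(b) the functions $\chi\om^N(t)$ are uniformly
bounded. So $\tilde u^N$ converges strongly in $L^2$ to a field $\tilde u$,
and both inequalities pass to the limit. In particular
$\|u(t)\|_2^2\geq|S^m|$, which gives (i) for large $n_0$.

As $t\to0$ the field $\tilde u$ stays bounded in $L^2$, and it is harmonic
outside a ball that shrinks to the origin. Hence its norm in
$L^2(|x|>\varrho)$ tends to zero, and the same inequalities give (ii). The
proof is complete.

\section{Extensions}\label{S:ext}

First, without viscosity the cores can be made as thin as we like. Then no
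ring has to be retired, and the construction works in three dimensions.

\begin{theorem}\label{T:euler}
There is a classical solution $u\in L^\infty L^2$ of the unforced Euler
equation on $\R^3\times[-1,0)$, smooth in $x$ and axisymmetric without
swirl, such that for every $\varrho>0$
\[
 \liminf_{t\to0^-}\int_{|x|<\varrho}|u(x,t)|^2dx\geq1 .
\]
\end{theorem}

\begin{proof}
Take $d=3$, $\nu=0$ and $\e=\ell^3$. Let all rings be active on $[0,T]$.
Omit the cut-offs $\chi_j$ and $\zeta(Z_i-Z_j)$. Replace (H2) by the
statement that $\om_j$ is supported in $B(X_j,\rho\ell)$. The finite
cascades are globally smooth by \cite{UY}, and \eqref{density} holds
because $\om_j/r$ is transported. In the units of Section~\ref{s:cores} we
have $v'=0$ and $\tau\lesssim\ell^{-5/2}$, so \eqref{numbers} holds. The
estimates of Sections~\ref{s:plan} and \ref{s:coll} use only $d\geq3$.

To recover the new (H2), choose $k$ with $\mu_k\leq\e^6$. By
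\eqref{density} the vorticity outside this level induces a velocity
$\lesssim\e^2$. So $|Kw-u^0|\lesssim\e\rho^{-4}$ on the annulus of
$\phi_{k+3}$. By \eqref{barrier}, $\Phi$ changes by $\lesssim\rho$ along a
particle path in this annulus. Hence no particle crosses it, and
Proposition~\ref{P:main} follows.

Each $\om_j/r$ stays in a compact subset of $\Pi$. It is transported by its
own field and by a field whose spatial derivatives near its support are
bounded independently of $N$. The usual planar estimates therefore bound
all its spatial derivatives independently of $N$. At a time $t>0$ the rings
of generation $n$ lie in $z\geq c_nt/2$, and $c_n\to\infty$. Their impulses
are summable. So along a subsequence $u^N$ converges locally uniformly for
$t>0$, with all spatial derivatives, to a classical solution of bounded
energy. The lower bound of Section~\ref{s:limit} is unchanged. It remains
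to reverse time and rescale.
\end{proof}

In the language of \cite{LS}, the energy measure of this solution has an
atom. Chae and Wolf \cite{CW} showed that atoms do not occur under a Type~I
bound on $\n u$. Our velocity is unbounded near spatial infinity at each
time, so there is no conflict with the global regularity theorem
of \cite{UY}.

Second, let us say what is missing for the Navier-Stokes equation in low
dimensions. A ring of radius $\ell$ and unit energy has Reynolds number
about $\mathrm{Re}=\ell^{-(d-2)/2}$. Section~\ref{s:cores} follows it over
nearly $\mathrm{Re}^{1/4}$ radii, and we need it to travel more than
$1/\ell$ radii. This is the condition $d>10$. A finer analysis of the cores
should lower the threshold. However, one expects a viscous ring to stall
after about $\mathrm{Re}$ radii, which is a short distance when $d=3$. The
spent rings would then lie in the way of the later trains, and we do not
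know how to control this interaction.

\end{document}
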